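\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[The abstract PNT with a general remainder]{The abstract PNT with a general remainder, up to a power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a Beurling system satisfies $N(x)=ax+O(x\e^{-\omega(\log x)})$. For a general class of functions $\omega$, we determine the largest possible error in the prime number theorem up to a bounded power of $\log x$. It is $x\exp\bigl(-\min_{L}(\omega(L)+\lambda L^{-1}\log x)\bigr)$, where $\lambda\in(1/11,6/7)$ is an absolute constant defined by an extremal problem. The case $\omega(u)=cu^{\beta}$ gives a precise form of a conjecture of Bateman and Diamond. For remainders $O(x^{\theta})$ with $1/2<\theta<1$, the same formula holds up to a factor $\exp(O((\log\log x)^{5}))$.
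\end{abstract}

\maketitle

\section{Introduction}

A Beurling system \cite{Beurling} consists of real numbers $1<p_1\le p_2\le\dotsb$ tending to infinity, the generalized primes, together with their finite products, the generalized integers. Let $\pi(x)$ and $N(x)$ be their counting functions, with multiplicities, and put $\Li(x)=\int_1^x(1-y^{-1})\dif y/\log y$. The problem of the abstract prime number theorem (PNT) is to estimate $\pi-\Li$ when all that is known is
\begin{equation}\label{N}\tag{N$_\omega$}
N(x)=ax+O\bigl(x\e^{-\omega(\log x)}\bigr)\qquad\text{for some }a>0.
\end{equation}

For $\omega(u)=(1-\theta)u$, Landau's method \cite{Landau} gives $\pi(x)-\Li(x)\ll x\exp(-c'\sqrt{\log x})$. Diamond, Montgomery, and Vorhauer \cite{DMV} proved that for $\theta>1/2$ only the value of $c'$ can be improved. The constants in Landau's method are studied further in \cite{Broucke25,BR}. At the other end of the scale, Nyman \cite{Nyman} proved that if $N(x)-ax\ll x\log^{-n}x$ for every $n$, then $\pi(x)-\Li(x)\ll x\log^{-n}x$ for every $n$.

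In between lie the remainders $\omega(u)=cu^{\beta}$, $0<\beta<1$, of Malliavin \cite{Malliavin}. He obtained the error $O(x\exp(-c'\log^{\alpha}x))$ with $\alpha=\beta/10$, and Hall's method \cite{Hall} gives $\alpha=\beta/(\beta+6.91)$; see \cite[Section 16.4]{DZ}. Bateman and Diamond \cite{BD} conjectured that $\alpha=\beta/(\beta+1)$ is admissible. The work closest to ours is that of Broucke \cite{Broucke}, who showed that no larger exponent is possible. His system satisfies \eqref{N} with $\omega(u)=cu^\beta$ for every $c<1/2$, and its Chebyshev function oscillates with amplitude $2x\exp\bigl(-(\beta+1)(\beta^{-1}\log x)^{\beta/(\beta+1)}\bigr)$. The converse problem, from $\pi$ to $N$, is treated in \cite{BDV}.

In this paper we find the worst error itself, up to a power of $\log x$, for general $\omega$. Throughout, $\omega\colon[0,\infty)\to[0,\infty)$ satisfies
\begin{equation}\label{omega}
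0\le\omega(v)-\omega(u)\le v-u\quad(u\le v),\qquad \lim_{u\to\infty}\frac{\omega(u)}{\log u}=\infty.
\end{equation}
The first condition says that the remainder in \eqref{N} is non-decreasing and that its ratio to $x$ is non-increasing. Only large $u$ matter, so in examples we tacitly modify $\omega$ on a bounded interval.

The answer involves one absolute constant. A \emph{template of length $\ell$} is a finite family $h_1,\dots,h_K$ of bounded measurable complex functions supported in $[0,\ell]$ such that
\begin{equation}\label{template}
1+2\Re\sum_{k=1}^{K}q_k(u)\e^{\I k\vartheta}\ge0\quad(u>0,\ \vartheta\in\R),
\qquad q_k(u):=u\sum_{n\ge1}\frac{(-1)^{n-1}}{n}h_k^{*n}(u).
\end{equation}
Here $*$ is additive convolution. We put $F_k(z)=1+\int_0^\ell h_k(u)\e^{-zu}\dif u$ and define
\begin{gather*}
\lambda:=\inf\{-\Re\rho:\ F_1(\rho)=0\text{ for some template of length }1\},\\
\omega^*(X):=\min_{L\ge1}\Bigl(\omega(L)+\frac{\lambda X}{L}\Bigr).
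\end{gather*}
We shall see that $1/11<\lambda<6/7$.

\begin{theorem}\label{main}
There is an absolute constant $B$ with the following property. Let $\omega$ satisfy \eqref{omega}, and suppose that $\omega(u)=O(u^{\beta})$ as $u\to\infty$ for some $\beta<1$.
\begin{enumerate}
\item[(i)] Every Beurling system with \eqref{N} satisfies
\[\pi(x)=\Li(x)+O\bigl(x(\log x)^{B}\e^{-\omega^*(\log x)}\bigr).\]
\item[(ii)] If $\omega$ has Lipschitz constant less than $1/2$, then some Beurling system with \eqref{N} satisfies
\[\pi(x)=\Li(x)+\Omega\bigl(x(\log x)^{-B}\e^{-\omega^*(\log x)}\bigr).\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{linear}
Without the hypothesis $\omega(u)=O(u^\beta)$, both assertions hold with $(\log x)^{\pm B}$ replaced by $\exp(\pm\log^{\tau}x)$, for every $\tau>0$. If $\omega(u)=(1-\theta)u$, they hold with $\exp(\pm B'(\log\log x)^5)$, where $B'$ depends on $\theta$.
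\end{theorem}

We record three consequences. First, for $\omega(u)=cu^\beta$ with $c>0$ and $0<\beta<1$, the worst error is
\[
x\exp\Bigl(-(\beta+1)\,c^{\frac1{\beta+1}}\bigl(\lambda\beta^{-1}\log x\bigr)^{\frac{\beta}{\beta+1}}+O(\log\log x)\Bigr).
\]
This contains the conjecture of Bateman and Diamond. For $c=1/2$, it also lowers the constant in the exponent of Broucke's example by the factor $(\lambda^{\beta}/2)^{1/(\beta+1)}$.

Second, let $\omega(u)=(\log u)^r$ with $r>1$. The minimum defining $\omega^*(X)$ occurs at $L\sim\lambda X/(r\log^{r-1}X)$, so that
\[\omega(X)-\omega^*(X)\sim r(r-1)(\log X)^{r-1}\log\log X.\]
Thus \emph{the remainder $x\exp(-(\log\log x)^r)$ always passes from $N$ to $\pi$ with the loss of only a power of $\log x$ if and only if $r<2$.}

Third, for $1/2<\theta<1$, the supremum of the admissible $c'$ in Landau's theorem is $2\sqrt{\lambda(1-\theta)}$. Broucke and R\'ev\'esz \cite{BR} discuss a conjecture which would make every $c'<2\sqrt{1-\theta}$ admissible. Since $\lambda<1$, that conclusion is false.

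We do not determine the numerical value of $\lambda$ or the exact power of $\log x$, and our examples do not reach remainders below $\sqrt x$.

Both halves of the proof rest on Lemma \ref{reg}, which turns an approximate template into an exact one with polynomial losses. The example follows the plan of \cite{DMV,Broucke}: a product of entire functions, each supplying a zero, is approximated by random primes. A template replaces the single oscillating term used there by a family of harmonics. The relation between $h_k$ and $q_k$ is a version of the integral equation studied in \cite{GS}. The transform $\omega^*$ is the one that Pintz \cite{Pintz} associates with a zero-free region, although our zeta functions need not continue past $\Re s=1$.

\section{Preliminaries}

We use the variables $u=\log x$ and $z=s-1$, and write $t=\Im z$ and $y_-=\max(-y,0)$. A hat denotes the Laplace transform of a function or measure on $[0,\infty)$, $\delta_0$ is the unit mass at $0$, and $\exp^*$ is the convolution exponential. The letter $C$ denotes an \emph{absolute} constant, which may change from line to line. From Section \ref{sec:example} on, implied constants and the meaning of ``large'' may depend on $\omega$, on the system, and on fixed auxiliary parameters.

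Given a system, let $\Pi(x)=\sum_{n}\pi(x^{1/n})/n$ and $\psi(x)=\int_1^x\log y\dif\Pi(y)$. Set
\[
\dif\mu(u)=\e^{-u}\dif\Pi(\e^u),\qquad \dif\nu(u)=\e^{-u}\dif N(\e^u),\qquad \dif\mu_0(u)=\frac{1-\e^{-u}}{u}\dif u.
\]
Then $\nu=\exp^*\mu$ and $\exp\hat\mu_0(z)=1+1/z$. We remove the pole from the zeta function by setting, for $\Re z>0$,
\[W(z)=\frac{z}{1+z}\hat\nu(z)=\exp\bigl(\hat\mu(z)-\hat\mu_0(z)\bigr).\]
The transform of $\e^{-u}N(\e^u)$ is $W(z)/z$, and
\begin{equation}\label{D}
D(u):=\e^{-u}\bigl(\psi(\e^u)-\e^u+1+u\bigr)\quad\text{has}\quad\hat D(z)=-\frac{W'(z)}{(1+z)W(z)}.
\end{equation}

The function $\omega^*$ is non-decreasing and concave. Taking $L=\sqrt X$ and $L=X^{1/(1+\beta)}$ in its definition gives
\begin{equation}\label{size}
\frac{\omega^*(X)^2}{X}\ll1,\qquad\text{and}\qquad\frac{\omega^*(X)^2}{X}\ll X^{-\frac{1-\beta}{1+\beta}}\quad\text{if }\omega(u)=O(u^\beta).
\end{equation}
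In particular, the slope of $\omega^*$ tends to $0$. Partial summation therefore transfers upper bounds of the shape occurring in our theorems between $\pi(x)-\Li(x)$ and $\psi(x)-x$, in either direction, at the cost of at most a factor $\log x$. So it suffices to study $D$.

We smooth with $k_T(v)=T\e^{-T^2v^2/4}/(2\sqrt\pi)$, whose two-sided transform is $\e^{z^2/T^2}$.

\begin{lemma}\label{unsmooth}
Let $a>0$. Suppose that $\Psi$ vanishes on $(-\infty,0)$, that $0\le\Psi(u)\ll\e^u$, and that $\e^u\Psi(u)$ is non-decreasing. If $X$ is large, $T\ge X$, and $|\Psi*k_T(y)-a|\le\eta$ for $|y-X|\le1$, then $\Psi(X)=a+O(\eta+X/T+\e^{-X})$.
\end{lemma}

\begin{proof}
For $0\le v\le2X/T$ we have $\e^{-2X/T}\Psi(X-v)\le\Psi(X)\le\e^{2X/T}\Psi(X+v)$. Take $y=X\pm X/T$, and note that the part of $k_T$ outside $[-X/T,X/T]$ contributes $O(\e^{-X})$.
\end{proof}

We turn to templates, setting $h_k=0$ for $k>K$. By \eqref{template}, $|q_k|\le1$ and $q_k(u)=O(u)$ near $0$. Hence
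\begin{equation}\label{Fexp}
F_k(z)=\exp\int_0^\infty q_k(u)\e^{-zu}\frac{\dif u}{u},\qquad-\frac{F_k'}{F_k}(z)=\hat q_k(z)\qquad(\Re z>0),
\end{equation}
first for large $\Re z$ and then by continuation. Thus $\lambda\ge0$.

Three operations preserve \eqref{template}. Replacing $h_k(u)$ by $\ell^{-1}h_k(u/\ell)$ shows that the infimum defining $\lambda$ becomes $\lambda/\ell$ for templates of length $\ell$. Replacing $h_k(u)$ by $h_k(u)\e^{-\I k\gamma u}$ allows us to make a given zero of $F_1$ real. Finally, averaging over $\vartheta+2\pi j/k$ shows that $(h_{kn})_{n\ge1}$ is a template. So for length $1$, every $F_k$ is zero-free in $\Re z>-\lambda$.

The next lemma is a classical inequality of Hermite--Biehler type.

\begin{lemma}\label{reflect}
Let $h$ be bounded and supported in $[0,\ell]$, and suppose that $F=1+\hat h$ has no zeros in $\Re z>\xi$. Let $\tilde F$ be either $F$ or $F(z)/(z-\rho)$, where $F(\rho)=0$. Then
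\[|\tilde F(\xi-y+\I t)|\le\e^{\ell y}|\tilde F(\xi+y+\I t)|\qquad(y\ge0,\ t\in\R).\]
\end{lemma}

\begin{proof}
We may take $\xi=0$. The function $\e^{-\ell z}\overline{\tilde F(-\bar z)}/\tilde F(z)$ is holomorphic on $\Re z\ge0$, since zeros on the imaginary axis cancel, and it has modulus $1$ on that axis. It is bounded, since $F(z)\to1$ as $z\to\infty$ in this half plane. Apply the Phragm\'en--Lindel\"of principle.
\end{proof}

\begin{lemma}\label{lambda}
We have $1/11<\lambda<6/7$.
\end{lemma}

\begin{proof}
For $R>0$, let $f(u)=\pi^{-1}\int_0^R\sqrt{y/(R-y)}\,\e^{-yu}\dif y>0$. Then $1-\hat f(z)=\sqrt{z/(z+R)}$, so $\int_0^\infty f=1$ and $u\sum_nf^{*n}(u)/n=(1-\e^{-Ru})/2$. The single function $h_1=-f1_{[0,1]}$ therefore has $-1/2\le q_1\le0$ and is a template, with $F_1(0)>0$. As $R\to\infty$ we have $\sqrt Rf(u)\to u^{-3/2}/(2\sqrt\pi)$, and $\sqrt Rf(u)\ll u^{-3/2}$ uniformly. By dominated convergence,
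\[
\sqrt R\,F_1(-y)=\sqrt R\Bigl(\int_1^\infty f(u)\dif u-\int_0^1f(u)(\e^{yu}-1)\dif u\Bigr)\to\frac1{\sqrt\pi}\Bigl(1-\sum_{n\ge1}\frac{y^n}{n!\,(2n-1)}\Bigr).
\]
For $y=6/7$, the first three terms of the series already add up to more than $1$. So $F_1$ has a zero in $(-6/7,0)$ when $R$ is large.

For the lower bound we use the method of Heath-Brown \cite{HB} and his polynomial
\[
(3+10\cos\vartheta)^2(9+10\cos\vartheta)^2=\sum_{k=0}^4a_k\cos k\vartheta,
\]
where $(a_k)=(14379,24480,14900,6000,1250)$. Take a template of length $1$ with a real zero $\rho$ of $F_1$, and let $\xi>-\lambda$. Differentiating the inequality of Lemma \ref{reflect} at $y=0$ gives, on $\Re z=\xi$,
\[
-\Re\frac{F_k'}{F_k}(z)\le\frac12,\qquad\Re\Bigl(-\frac{F_1'}{F_1}(z)+\frac1{z-\rho}\Bigr)\le\frac12.
\]
Since $|F_k|$ is bounded below on $\Re z\ge\xi$, the function $F_k'/F_k$ lies in the Hardy space $H^2$ of that half plane. Let $\phi(u)=\max(1-|u|/b,0)$, which has a non-negative Fourier transform. By Parseval's formula, $\int_0^b\phi(u)\e^{-\xi u}\Re q_k(u)\dif u\le1/2$, and the same holds with $q_1(u)+\e^{\rho u}$ in place of $q_k(u)$.

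Now \eqref{template} implies $a_0+\sum_{k\ge1}a_k\Re q_k\ge0$. Integrate this against $\phi(u)\e^{-\xi u}$, and let $\xi$ and $\rho$ tend to $-\lambda$. We obtain
\[
12240\,b-14379\int_0^b\phi(u)\e^{\lambda u}\dif u\le23315.
\]
If $\lambda\le1/11$ and $b=8.8$, the integral is at most $8.8(\e^{0.8}-1.8)/0.64<5.86$. The left side then exceeds $23450$, a contradiction.
\end{proof}

\section{Regularization}

\begin{lemma}\label{reg}
Let $L$ be large, let $\log^2L\le U\le\sqrt L$, and put $\ell=L+U\log^2L$ and $K=\lfloor L^3\rfloor$. Let $m$ be a positive measure on $(U,\infty)\times\R/2\pi\mathbb Z$, and let $m_k$ be the projection of $\e^{-\I k\vartheta}\dif m(u,\vartheta)$ onto the $u$-axis. Assume the following.
\begin{enumerate}
\item[(a)] $\bigl|\int_{(U,v]}u\dif m_0(u)-(v-U)\bigr|\le L^{-4}$ for all $v\ge U$.
\item[(b)] For $1\le k\le K$ there is a holomorphic function $Y_k$ on $|w|\le L^4$ with
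\begin{align*}
|Y_k(w)|&\le L^5\e^{L(\Re w)_-}&&\text{if }\Re w\ge-2/U,\\
|Y_k(w)-\exp\hat m_k(w)|&\le L^{-60}&&\text{if }\Re w\ge L^{-3}.
\end{align*}
\item[(c)] $|Y_1(\xi_0)|\le L^{-60}$ for some $\xi_0\in[-1/L,1/L]$.
\end{enumerate}
Then there is a template $h_1,\dots,h_K$ of length $\ell$ such that:
\begin{enumerate}
\item[(i)] $h_k\in C^2(\R)$ is supported in $[U/2,\ell]$, and $|h_k|,|h_k'|,|h_k''|\le L^{12}$;
\item[(ii)] the trigonometric polynomial in \eqref{template} is at least $L^{-2}$, and $|F_k(z)|\ge L^{-3}$ for $\Re z\ge-L^{-2}/2$;
\item[(iii)] $F_1$ has a real zero $\rho=\xi_0+O(L^{-2})$ with $|F_1'(\rho)|\ge L^{-20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We smooth $m$ in both variables by operations that respect convolution, and then truncate. In the variable $u$ we use subordination.

\emph{Smoothing.} Put $\epsilon=L^{-2}$ and
\[
\varphi(z)=\frac{\sqrt{1+2\epsilon z}-1}{\epsilon},\qquad\Gamma(u,v)=\frac1{\sqrt{2\pi\epsilon v}}\exp\Bigl(-\frac{(u-v)^2}{2\epsilon v}\Bigr).
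\]
The Laplace transform of the inverse Gaussian distribution is
\begin{equation}\label{IG}
\int_0^\infty\frac uv\,\Gamma(u,v)\e^{-zv}\dif v=\e^{-u\varphi(z)}\qquad(u>0).
\end{equation}
For $\Re z\ge-1$ we have $|\varphi(z)|\le2|z|$ and $\Re\varphi(z)\ge\varphi(\Re z)$. If moreover $|z|\ge L^3$, then $\Re\varphi(z)\ge L\sqrt{|z|/2}-L^2\ge|z|^{1/2}$. For $y\in[-1,1]$ we have $y-\epsilon y^2\le\varphi(y)\le y$. Define
\begin{gather*}
w_k(z)=\varphi(z)+(k+1)\epsilon,\qquad\Phi_k(z)=\exp\hat m_k(w_k(z)),\\
P_k(v)=\int\Gamma(u,v)\e^{-(k+1)\epsilon u}u\dif m_k(u).
\end{gather*}
By \eqref{IG}, $-\Phi_k'/\Phi_k=\hat P_k$ for $\Re z>0$.

As a function of $u$, $\Gamma(u,v)$ is a unimodal probability density, and it is at most $L$ for $u\ge U$. So (a) and integration by parts give $|P_k(v)|\le(1+2L^{-3})\e^{-(k+1)\epsilon U}$ for $k\ge0$. In particular, $P_0\le1-\epsilon U/2$ and $\sum_{k>K}|P_k|\ll L^2\e^{-L}$. The positivity of $m$ and of the Poisson kernel gives $P_0+2\Re\sum_{k\ge1}P_k\e^{\I k\vartheta}\ge0$. Hence
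\begin{equation}\label{slack}
1+2\Re\sum_{k=1}^KP_k(v)\e^{\I k\vartheta}\ge2L^{-2}.
\end{equation}

\emph{Truncation.} By (a), $\hat m_0(\xi)\le2\log L$ for $\xi\ge\epsilon/2$, and $\hat m_0(\xi)\le\e^{-U\xi}$ for $\xi\ge1/2$. Let $1\le k\le K$ and $\Re z\ge-\epsilon$. Then $\Re w_k(z)\ge\epsilon/2$, so
\begin{equation}\label{Phi}
L^{-2}\le|\Phi_k(z)|\le L^2,\qquad\text{and}\qquad\Phi_k(z)-1\ll\e^{-U\sqrt{|z|}}\quad\text{if }|z|\ge L^3.
\end{equation}
Consequently $\Phi_k=1+\hat f_k$, where $f_k$ is smooth on $\R$ and vanishes on $(-\infty,0]$. For $n=0,1,2$,
\begin{equation}\label{fk}
f_k^{(n)}(v)=\frac1{2\pi\I}\int_{\Re z=-\epsilon}z^n(\Phi_k(z)-1)\e^{zv}\dif z\ll L^{5+3n}\e^{-\epsilon v}.
\end{equation}
We claim that
\begin{equation}\label{tails}
f_k^{(n)}(v)\ll L^{-51}\e^{-\epsilon v}\qquad\text{for }v\notin[U/2+1,\ell-1].
\end{equation}
For $0\le v<U/2+1$, moving the line to $\Re z=1$ gives the bound $O(L^9\e^{v-U})$, which suffices.

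Let $v>\ell-1$. The part $|t|\ge L^3$ of the integral is negligible by \eqref{Phi}. On the remaining segment we replace $\Phi_k$ by $Y_k\circ w_k$, at a cost of $O(L^{-51}\e^{-\epsilon v})$, and then move the segment to $\Re z=-1/U$. On the horizontal sides, $\Re w_k\ge L^{3/2}$, so $Y_k(w_k)-1\ll L^{-60}$ by (b). On the new vertical side, $\Re w_k\ge-1/U-\epsilon$, so this side contributes $O(L^{14}\e^{-(v-L)/U})$. As $(v-L)/U-\epsilon v\ge\log^2L-1$, the claim follows.

Take a smooth cutoff $\chi$ supported in $[U/2,\ell]$ and equal to $1$ on $[U/2+1,\ell-1]$, with $\chi,\chi',\chi''\ll1$. Put $F_k^\circ=1+\widehat{\chi f_k}$. By \eqref{tails} and two integrations by parts, $F_k^\circ-\Phi_k$ and its derivative are $O(L^{-47}/(1+|z|^2))$ for $\Re z\ge-\epsilon/2$.

\emph{The zero.} Let $\rho=\xi_0+O(L^{-2})$ be the real solution of $w_1(\rho)=\xi_0$. The function $F_1^\circ-Y_1\circ w_1$ is $O(L^{-47})$ on $|z-1/L|\le1/L$. By \eqref{fk} and (b), it is $O(L^6)$ on $|z-1/L|\le9/L$. The three circles theorem shows that it is $O(L^{-41/2})$ on $|z-1/L|\le3/L$. With (c), we get $|F_1^\circ(\rho)|\le L^{-20}$.

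Fix a smooth $b$ supported in $[1/4,1/2]$ with integral $1$, and put $b_L(v)=L^{-1}b(v/L)\e^{\rho v}$, so that $\hat b_L(\rho)=1$. Define
\[
h_1=\chi f_1-F_1^\circ(\rho)b_L\pm L^{-20}(b_L'-\rho b_L),\qquad h_k=\chi f_k\quad(2\le k\le K).
\]
Then (i) holds, and $F_1(z)=F_1^\circ(z)+\bigl(-F_1^\circ(\rho)\pm L^{-20}(z-\rho)\bigr)\hat b_L(z)$. So (iii) holds for at least one choice of sign.

For $\Re z\ge-\epsilon/2$, both $F_k-\Phi_k$ and its derivative are $O(L^{-19}/(1+|z|^2))$. Also $\Phi_k'\ll L^4$ there, by \eqref{Phi} and Cauchy's estimate. It follows that $|F_k|\ge L^{-3}$ and
\[\frac{F_k'}{F_k}(z)-\frac{\Phi_k'}{\Phi_k}(z)\ll\frac{L^{-11}}{1+|z|^2}.\]
By Laplace inversion, the continuous functions $q_k$ and $P_k$ differ by $O(L^{-11})$. Since $K\le L^3$, \eqref{slack} now gives (ii), and with it \eqref{template}.
\end{proof}

\section{The example}\label{sec:example}

In this section and the next two, $\omega$ has Lipschitz constant $c<1/2$. We first construct a single factor of the zeta function.

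\begin{lemma}\label{factor}
Let $\ell$ be large and $\gamma\ge\e^{\omega(\ell)}$. There is a real $g\in C^2(\R)$, supported in $[\frac13\log^2\ell,\ell]$ and with $|g|\le\ell^C$, such that $G=1+\hat g$ and $Q(u)=u\sum_{n\ge1}(-1)^{n-1}g^{*n}(u)/n$ satisfy
\begin{gather}
|\hat g(z)|\le\ell^C\e^{\ell(\Re z)_-}\sum_{0<|k|\le\ell^3}(1+|t-k\gamma|)^{-2},\label{ghat}\\
Q(u)\ge-1+\tfrac12\ell^{-2},\qquad|Q(u)|\le\ell^C\e^{-u/(2\ell^2)}.\label{Q}
\end{gather}
Moreover, $G$ has a zero $\rho=-\lambda/\ell+\I\gamma+O(\ell^{-2}\log^4\ell)$ with $|G'(\rho)|\ge\ell^{-C}$.
\end{lemma}

\begin{proof}
Define $L$ by $\ell=L+\log^4L$, and let $U=\log^2L$. Choose a template of length $L$ for which $F_1$ has a real zero $\xi_0\in[-\lambda/L-L^{-2},-\lambda/L]$. We apply Lemma \ref{reg} to
\begin{gather*}
\dif m=\Bigl(1+2\Re\sum_kq_k(u)\e^{\I k\vartheta}\Bigr)\frac{\dif u}{u}\frac{\dif\vartheta}{2\pi}\qquad(u>U),\\
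Y_k(w)=F_k(w)\exp\Bigl(-\int_0^Uq_k(u)\e^{-wu}\frac{\dif u}u\Bigr).
\end{gather*}
Conditions (a) and (c) are clear, and $Y_k=\exp\hat m_k$ for $\Re w>0$ by \eqref{Fexp}. In particular, $|Y_k|\le L$ for $\Re w\ge1/L$. For $1/L\le y\le2/U$, Lemma \ref{reflect} gives
\[
|Y_k(-y+\I t)|\le\e^{Ly}|Y_k(y+\I t)|\exp\int_0^U\frac{2\sinh(yu)}{u}\dif u\ll L\e^{Ly}.
\]
Since $Y_k$ is bounded in the strip $|\Re w|\le1/L$, it is $O(L)$ there as well. So (b) holds.

From now on, $h_k,q_k,F_k$ refer to the template supplied by Lemma \ref{reg}. Put $h_{-k}=\overline{h_k}$ and
\[g(u)=\sum_{0<|k|\le K}h_k(u)\e^{\I k\gamma u}.\]
By (i), $\hat h_k(z)$ and $\hat h_k'(z)$ are $O(\ell^C\e^{\ell(\Re z)_-}(1+|z|)^{-2})$, which gives \eqref{ghat}.

Given $t$, let $k$ be an index in this sum with $k\gamma$ nearest to $t$. Put $s(t)=\sum_{k'\ne k}(1+|t-k'\gamma|)^{-2}$, summed over the other indices. Then $s(t)\ll\gamma^{-2}$ and $\int s(t)\dif t\ll K/\gamma$. For $\Re z\ge-3/\ell$, the function $G(z)-F_k(z-\I k\gamma)$ and its derivative are $O(\ell^Cs(t))$. Note that $\gamma$ exceeds any fixed power of $\ell$ when $\ell$ is large. So (iii) and Rouch\'e's theorem, on a circle of radius $1/\gamma$, give the zero $\rho$ and the bound for $G'(\rho)$.

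By (ii), for $\Re z\ge-\ell^{-2}/2$ we have $|G(z)|\gg\ell^{-3}$ and
\[
\frac{G'}{G}(z)-\sum_{0<|k'|\le K}\frac{F_{k'}'}{F_{k'}}(z-\I k'\gamma)\ll\ell^Cs(t).
\]
We invert $\hat Q=-G'/G$ on the line $\Re z=-\ell^{-2}/2$. This gives the second bound in \eqref{Q}, and also $Q(u)=2\Re\sum_{k=1}^Kq_k(u)\e^{\I k\gamma u}+O(\ell^C/\gamma)$. The first bound now follows from (ii).
\end{proof}

Let $X_1<X_2<\dotsb$ be large. For each $j$, choose $\ell_j\le X_j$ with
\begin{equation}\label{ellj}
\omega(\ell_j)+\lambda X_j/\ell_j\le\omega^*(X_j)+1.
\end{equation}
The smaller of $X_j$ and a minimizer for $\omega^*(X_j)$ will do. Then $\ell_j\gg X_j/\omega^*(X_j)\gg\sqrt{X_j}$. Put
\[\gamma_j=\ell_j^{A_0}\e^{\omega(\ell_j)},\qquad u_j=\tfrac13\log^2\ell_j,\]
where the absolute constant $A_0>0$ is fixed in the next section. Let $g_j,G_j,Q_j,\rho_j$ be given by Lemma \ref{factor}, and set $D_j(u)=\int_0^uQ_j(v)\e^{v-u}\dif v$.

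We take each $X_j$ so large in terms of its predecessors that $\ell_j\ge2^j$, $u_j>2X_{j-1}$, $|\hat g_j(0)|\le2^{-j}$, and
\begin{align}
|G_1(z)\dotsm G_{j-1}(z)|&\le\ell_j&&(\Re z\ge-1),\label{sep1}\\
\e^{-u}+\sum_{i<j}|Q_i(u)|&\le\tfrac14\ell_j^{-2}&&(u\ge u_j),\label{sep2}\\
\sum_{i<j}|D_i(u)|&\le\exp(-X_j^{2/3})&&(u\ge X_j).\label{sep3}
\end{align}
This is possible because each $Q_i$ decays exponentially and $u_j/\log\ell_j\to\infty$.

Define a continuous prime counting function $\Pi_{\mathrm c}$, with $\Pi_{\mathrm c}(1)=0$, by
\[
\e^{-u}\dif\Pi_{\mathrm c}(\e^u)=\dif\mu_{\mathrm c}(u):=\Bigl(1-\e^{-u}+\sum_jQ_j(u)\Bigr)\frac{\dif u}{u}.
\]
The sum is locally finite, as $Q_j$ vanishes below $u_j$. By \eqref{Q} and \eqref{sep2}, the bracket is at least $\ell_j^{-2}/4$ on $[u_j,u_{j+1})$. So $\Pi_{\mathrm c}$ is increasing and unbounded. For every $\eta>0$ we have $\sum_j\ell_j^C\e^{-\eta u_j}<\infty$, whence $\hat\mu_{\mathrm c}(\eta)<\infty$ and $\Pi_{\mathrm c}(x)\ll x^{1+\eta}$.

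As generalized primes we take the points of a Poisson process on $(1,\infty)$ with intensity $\dif\Pi_{\mathrm c}$. This is a variant of the random approximations in \cite{DMV,BV}. We use moments of the zeta function in place of the pointwise bounds found there, which would lose too much.

The process $\pi(x)-\Pi_{\mathrm c}(x)$ is a martingale with variance $\Pi_{\mathrm c}(x)$. Doob's inequality on the intervals $[1,2^n]$ and the Borel--Cantelli lemma show that, almost surely,
\begin{equation}\label{close}
\pi(x)-\Pi_{\mathrm c}(x)\ll x^{1/2+\eta},\qquad\Pi(x)-\pi(x)\ll x^{1/2+\eta}\qquad\text{for every }\eta>0.
\end{equation}

\section{Asymptotics of $N$}

We show that \eqref{N} holds almost surely. Fix $c<c_1<c_2<1/2$, and put
\[
Z(z)=\exp\int_1^\infty x^{-1-z}\dif(\Pi-\Pi_{\mathrm c})(x),\qquad Z_1(z)=\exp\int_1^\infty x^{-1-z}\dif(\pi-\Pi_{\mathrm c})(x).
\]
By \eqref{close}, these are holomorphic for $\Re z>-1/2$, and $|Z|\ll|Z_1|$ for $\Re z\ge-c_2$.

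For bounded $f$ of bounded support, Campbell's formula states that $\mathbb E\exp\sum_pf(p)=\exp\int(\e^f-1)\dif\Pi_{\mathrm c}$. Apply it to truncations of $n\Re x^{-1-z}$, and use $\e^{ny}-1-ny\le\e^ny^2$ for $|y|\le1$. By Fatou's lemma, for every $n\ge1$,
\begin{equation}\label{moments}
\mathbb E|Z_1(z)|^n\le\exp\Bigl(\e^n\int_1^\infty x^{2c_2-2}\dif\Pi_{\mathrm c}(x)\Bigr)<\infty\qquad(\Re z\ge-c_2).
\end{equation}
Hence $|Z_1|^n/(1+t^2)$ is almost surely integrable over the strip $-c_2\le\Re z\le2$. The sub-mean value inequality then gives, for every $\eta>0$,
\begin{equation}\label{Lind}
Z(z)\ll(1+|t|)^\eta\qquad(-c_1\le\Re z\le1).
\end{equation}

We have $\exp^*(\mu-\mu_0)=\exp^*(\mu-\mu_{\mathrm c})*(\delta_0+g_1)*(\delta_0+g_2)*\dotsb$. Expanding the product telescopically gives a locally finite decomposition
\[
\e^{-u}N(\e^u)=\sum_{j\ge0}n_j(u),\qquad\hat n_0=\frac Zz,\qquad\hat n_j=\frac{Z\hat g_jG_1\dotsm G_{j-1}}{z}\quad(j\ge1).
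\]
For $j\ge1$ and $\xi\in\{1/\ell_j,c\}$, let $I_j(\xi)$ be the integral of $|Z_1\hat g_jG_1\dotsm G_{j-1}/z|$ over the line $\Re z=-\xi$. For $k\ne0$ we have $\int|z|^{-1}(1+|t-k\gamma_j|)^{-2}\dif t\ll\ell_j/\gamma_j$ on this line. So \eqref{ghat}, \eqref{sep1}, and \eqref{moments} give
\[\mathbb EI_j(\xi)\ll\ell_j^{C_0}\e^{\xi\ell_j}/\gamma_j,\]
where $C_0$ is absolute and independent of $A_0$. Take $A_0=C_0+2$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $I_j(\xi)\ll\ell_j^{-1}\e^{\xi\ell_j-\omega(\ell_j)}$ for all $j$ and both values of $\xi$. We fix a realization for which this, \eqref{close}, and \eqref{Lind} hold.

Move the inversion integral for $n_j$ from $\Re z=1$ to $\Re z=-\xi$. If $a_j$ is the residue at $0$, we get
\[
n_j(u)-a_j\ll\ell_j^{-1}\exp\bigl(-\omega(\ell_j)+\xi(\ell_j-u)\bigr)\qquad(u\ge0).
\]
Choose $\xi=1/\ell_j$ if $u\le\ell_j$, and $\xi=c$ otherwise. In both cases the bound is $O(\ell_j^{-1}\e^{-\omega(u)})$. Therefore
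\[\sum_{j\ge1}n_j(u)=\sum_{j\ge1}a_j+O(\e^{-\omega(u)}).\]

For $n_0$, take $T=\e^X$ and $|y-X|\le1$. Shifting to $\Re z=-c_1$ and using \eqref{Lind} with $\eta=c_1-c$ gives $n_0*k_T(y)=Z(0)+O(\e^{-cX})$. Thus the convolution of $\e^{-u}N(\e^u)$ with $k_T$ equals $a+O(\e^{-\omega(X)})$ at $y$, where
\[a=Z(0)+\sum_{j\ge1}a_j=Z(0)\prod_{j\ge1}G_j(0)>0.\]
Lemma \ref{unsmooth} now yields \eqref{N}.

\section{Oscillation of $\psi$}

By \eqref{close}, $D(u)=\sum_iD_i(u)+O(\e^{-u/3})$. On $[X_j,2X_j]$ the terms with $i>j$ vanish, so \eqref{sep3} gives
\begin{equation}\label{DDj}
D(u)=D_j(u)+O\bigl(\exp(-X_j^{2/3})\bigr)\qquad(X_j\le u\le2X_j).
\end{equation}
We drop the index $j$ from $X,\ell,\gamma,g,G,\rho$. Since $G(\rho)=0$, the function
\[\phi(u)=\e^{\rho u}\Bigl(1+\int_0^ug(v)\e^{-\rho v}\dif v\Bigr)\qquad(u\ge0)\]
vanishes for $u\ge\ell$. It satisfies $|\phi|\le\ell^C$ and $\hat\phi(z)=G(z)/(z-\rho)$. Hence $D_j*\phi$ has transform $-G'(z)/((1+z)(z-\rho))$. As $-G'$ is the transform of $ug(u)$, which is supported in $[0,\ell]$, partial fractions give
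\[
D_j*\phi(X+\ell)=\frac{-G'(\rho)\e^{\rho(X+\ell)}+G'(-1)\e^{-X-\ell}}{1+\rho}.
\]
The second term in the numerator is $O(\ell^C\e^{-X})$, which is negligible. So some $u\in[X,X+\ell]$ has $|D_j(u)|\gg\ell^{-C}\gamma^{-1}\e^{X\Re\rho}$.

We insert the values of $\gamma$ and $\rho$, and use \eqref{ellj}, the bound $1/\ell\ll\omega^*(X)/X$, and $\omega^*(X)\le\omega^*(u)$. The resulting lower bound is at least $\exp(-O(\sqrt X))$, so it dominates the error in \eqref{DDj}. We conclude that
\[
|D(u)|\gg u^{-C}\exp\Bigl(-\omega^*(u)-O\Bigl(\frac{\omega^*(X)^2}{X}\log^4X\Bigr)\Bigr).
\]
In view of \eqref{size}, this proves Theorem \ref{main}(ii) and the corresponding assertions of Theorem \ref{linear}.

\section{The upper bound}

Now consider any system satisfying \eqref{N}. Put
\[E(u)=\e^{-u}N(\e^u)-a,\qquad\Delta(u)=\e^{-u}\bigl(\Pi(\e^u)-\Li(\e^u)\bigr).\]
For $u>0$ we have $\dif\nu=\dif E+(a+E)\dif u$ and $\dif\mu-\dif\mu_0=\dif\Delta+\Delta\dif u$. Also $W(z)=a+z\hat E(z)$. We approximate $W$ by the entire functions
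\[W_L(z)=a+z\int_0^LE(u)\e^{-zu}\dif u.\]
Here $W_L$ is the transform of the measure $\sigma_L=(\nu-(a+E)\dif u)|_{[0,L]}-E(L)\delta_L$, where $\delta_L$ is the unit mass at $L$. This measure has total variation $O(L)$ and agrees with $\exp^*(\mu-\mu_0)$ on $[0,L)$. Thus
\begin{equation}\label{WL}
W_L(z)\ll L\e^{L(\Re z)_-},\qquad\text{and}\qquad W(z)-W_L(z)\ll\frac{|z|\e^{-\omega(L)}}{\Re z}\quad\text{if }\Re z>0.
\end{equation}

Let $U=U(L)=L^{\tau}$, with $0<\tau\le1/2$ fixed. If $\omega(u)=(1-\theta)u$, take $U(L)=\log^3L$ instead. By Nyman's theorem in the first case and Landau's in the second,
\begin{equation}\label{weak}
\sup_{u\ge U(L)}u^3|\Delta(u)|\ll_nL^{-n}\quad\text{for every }n,\qquad\mu([0,u])=\log u+O(1)\quad(u\ge1).
\end{equation}
Set $\eta(L)=\lambda/L-2U(L)L^{-2}\log^2L$. For large $L$ this is at least $\lambda/(2L)$.

\begin{lemma}\label{zerofree}
There is an absolute constant $A$ such that, for large $L$,
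\[|W_L(z)|\ge L^{-A}\qquad\text{if }-\eta(L)\le\Re z\le1/L\text{ and }|t|\le L^{-A}\e^{\omega(L)}.\]
\end{lemma}

\begin{proof}
Write the point as $\xi_0+\I\gamma$. Suppose first that $|\gamma|\le2L^4$. Consider the discs with center $2/L+\I\gamma$ and radii $1/L$, $3/L$, $9/L$, and put $S(z)=\int_{[0,L]}\e^{-zu}\dif(\mu-\mu_0)(u)$. On the largest disc, $|S|\le C\log L$ and $W_L\ll L$. On the smallest, \eqref{WL} and \eqref{weak} show that $W-W_L$ and
\[\log W(z)-S(z)=-\Delta(L)\e^{-zL}+(1+z)\int_L^\infty\Delta(u)\e^{-zu}\dif u\]
are $O(L^{-n})$ for every $n$. By the three circles theorem, $W_L-\e^S=O(L^{-n})$ for every $n$ on the middle disc, which contains our point. So $|W_L(\xi_0+\I\gamma)|\ge L^{-C}$.

Now let $2L^4\le|\gamma|\le L^{-71}\e^{\omega(L)}$, and suppose that $|W_L(\xi_0+\I\gamma)|\le L^{-65}$. Let $m$ be the image of $\mu|_{(U,\infty)}$ under $u\mapsto(u,\gamma u)$, and put
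\[
Y_k(w)=\Bigl(1+\frac1z\Bigr)W_L(z)\exp\Bigl(-\int_{[0,U]}\e^{-zu}\dif\mu(u)\Bigr),\qquad z=w+\I k\gamma.
\]
We check the hypotheses of Lemma \ref{reg}. Condition (a) follows from \eqref{weak} by partial integration. For $|w|\le L^4$ and $1\le k\le K$ we have $1\le|z|\le2L^3|\gamma|$. For $\Re w\ge-2/U$, the exponential factor is $O(U^{\e^2})=o(L^4)$. Replacing $W_L$ by $W$ in $Y_k(w)$ gives exactly $\exp\hat m_k(w)$ when $\Re w>0$. So (b) follows from \eqref{WL}, and (c) follows from our supposition.

We obtain a template of length $L+U\log^2L$ with a zero of $F_1$ at $\xi_0+O(L^{-2})$. By the definition of $\lambda$,
\[\xi_0\le-\frac{\lambda}{L+U\log^2L}+O(L^{-2})<-\eta(L),\]
a contradiction.
\end{proof}

To avoid losing the length of the contour, we use a mollifier, as in Carlson's method for zero-density estimates. Let $M_\ell$ be the transform of $\exp^*(\mu_0-\mu)|_{[0,2\ell)}$. The variation of this measure is dominated by $\exp^*(\mu_0+\mu)=\nu+\nu([0,u])\dif u$. So its total variation is $O(\ell^2)$, and $M_\ell(z)\ll\ell^2\e^{2\ell(\Re z)_-}$.

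\begin{lemma}\label{mean}
For $\ell\le L\le2\ell$ and $|\xi|\le1/\ell$,
\[\int_{|t|\le\e^{\omega(\ell)}}|1-W_LM_\ell|^2(\xi+\I t)\dif t\ll\ell^C.\]
The same holds with $W$ in place of $W_L$ if $1/(30\ell)\le\xi\le1/\ell$.
\end{lemma}

\begin{proof}
Put $T=\e^{\omega(\ell)}$. The function $1-W_{2\ell}M_\ell$ is the transform of a measure $b$ supported in $[2\ell,4\ell]$. In the convolution defining $b$ on that interval, at least one variable is $\ge\ell$. By \eqref{N}, $\nu$ and $|\sigma_{2\ell}|$ give mass $O(1/T)$ to each interval of length at most $1/T$ in $[\ell,\infty)$. Hence $|b|((u,u+1/T])\ll\ell^2/T$ for all $u$.

As in Gallagher \cite{Gallagher}, apply Plancherel's theorem to $(\e^{-\xi u}b)*1_{[0,1/T)}$. This gives
\[\int_{-T}^T|\hat b(\xi+\I t)|^2\dif t\ll T^2\int|b|((u,u+1/T])^2\dif u\ll\ell^5.\]
Plancherel's theorem also gives
\[\int_{-T}^T|W_L-W_{2\ell}|^2(\xi+\I t)\dif t\ll T^2\int_\ell^{2\ell}|E(u)|^2\e^{-2\xi u}\dif u\ll\ell,\]
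and likewise for $W-W_{2\ell}$ in the stated range of $\xi$. The lemma follows.
\end{proof}

Let $X$ be large and $|y-X|\le1$. Put
\[T_\ell=X^{-A-2}\e^{\omega(\ell)},\qquad\kappa_\ell(z)=\e^{z^2/T_\ell^2},\qquad\Lambda=\lfloor X/25\rfloor.\]
Let $\ell_0$ be the least integer with $T_{\ell_0}\ge1$. By \eqref{omega}, $T_\ell\le T_{\ell+1}\le\e T_\ell$, $T_\Lambda\ge X$, $\ell_0<\Lambda$, and $\ell_0\to\infty$ with $X$. For integers $\ell_0\le\ell\le\Lambda$, define
\[
J_\ell=-\frac1{2\pi\I}\int_{1/X-\I XT_\ell}^{1/X+\I XT_\ell}\frac{W_\ell'(z)}{W_\ell(z)}\,\frac{\kappa_\ell(z)\e^{zy}}{1+z}\dif z,\qquad H=\min_{\ell_0\le\ell\le\Lambda}\bigl(\omega(\ell)+\eta(\ell)X\bigr).
\]
Note that $H\le\omega(\Lambda)+O(1)\le X/25+O(1)$. We will show that
\begin{equation}\label{steps}
J_{\ell_0},\qquad J_{\ell+1}-J_\ell\quad(\ell_0\le\ell<\Lambda),\qquad D*k_{T_\Lambda}(y)-J_\Lambda
\end{equation}
are all $O(X^C\e^{-H})$. Because of the Gaussian factors, the horizontal segments and the changes of integration range below contribute $O(\e^{-X})$.

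For $J_{\ell_0}$, shift to $\Re z=-\eta(\ell_0)$ using Lemma \ref{zerofree}. This gives $O(X^C\e^{-\eta(\ell_0)X})$, which suffices since $\e^{\omega(\ell_0)}\le X^C$.

Next, write $J_{\ell+1}-J_\ell$ as one integral over $|t|\le XT_{\ell+1}$. Lemma \ref{zerofree} applies to both $W_\ell$ and $W_{\ell+1}$ at these heights. Put $V=W_{\ell+1}-W_\ell$ and $\mathcal W=W_\ell W_{\ell+1}$. The integrand is $-\e^{zy}R/\mathcal W$, where
\[
(1+z)R=(V'W_\ell-VW_\ell')\kappa_{\ell+1}+W_\ell'W_{\ell+1}(\kappa_{\ell+1}-\kappa_\ell).
\]
For $|\Re z|\le1/2$ we have
\[
V,V'\ll(1+|z|)\ell\,\e^{-\omega(\ell)+\ell(\Re z)_-},\qquad\kappa_{\ell+1}-\kappa_\ell\ll\frac{|z|}{T_\ell}\e^{-t^2/T_{\ell+1}^2},
\]
and therefore
\[R(z)\ll X^C\exp\bigl(-\omega(\ell)+2\ell(\Re z)_--t^2/T_{\ell+1}^2\bigr).\]
With $M=M_\ell$, we split the integral according to
\[\frac1{\mathcal W}=\frac{(1-\mathcal WM^2)^2}{\mathcal W}+M^2(2-\mathcal WM^2).\]
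The second term is entire and $O(X^C\e^{10\ell(\Re z)_-})$ in this strip. Moving its integral to $\Re z=-1/2$ gives $O(X^C\e^{(12\ell-X)/2})=O(\e^{-X/4})$.

For the first term, move to $\Re z=-\min(\eta(\ell),\eta(\ell+1))$, where $1/\mathcal W\ll X^C$. Since
\[1-\mathcal WM^2=(1-W_\ell M)+W_\ell M(1-W_{\ell+1}M),\]
Lemma \ref{mean} gives $\int|1-\mathcal WM^2|^2\dif t\ll X^C$ on the segment. The contribution is thus
\[\ll X^C\exp\bigl(-\omega(\ell)-X\min(\eta(\ell),\eta(\ell+1))\bigr)\ll X^C\e^{-H}.\]

For the last quantity in \eqref{steps} we use \eqref{D} and stay on $\Re z=1/X$. On this line, $|W|^{\pm1}\le\exp(\hat\mu(1/X)+\hat\mu_0(1/X))\ll X^2$, and $W'/W\ll X^2$. Now put $V=W-W_\Lambda$, $\mathcal W=WW_\Lambda$, and $M=M_\Lambda$. The integrand is $-\kappa_\Lambda\e^{zy}R/\mathcal W$, where
\[R=\frac{V'W_\Lambda-VW_\Lambda'}{1+z},\qquad\frac R{\mathcal W}=RM^2+\frac{R\,(1-\mathcal WM^2)}{\mathcal W}.\]
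Since $V=z\int_\Lambda^\infty E(u)\e^{-zu}\dif u$, both $V/(1+z)$ and $V'/(1+z)$ are transforms of functions that are $O((1+u)\e^{-\omega(\Lambda)})$. Hence $R$ and $RM^2$ are transforms of functions that are $O(X^C(1+u)\e^{-\omega(\Lambda)})$. The term $RM^2$ contributes the convolution of such a function with $k_{T_\Lambda}$, which is $O(X^C\e^{-\omega(\Lambda)})$ at $y$. By Plancherel's theorem, the $L^2$ norm of $R$ on the line is also $O(X^C\e^{-\omega(\Lambda)})$. So the other term obeys the same bound, by the Cauchy--Schwarz inequality and Lemmas \ref{zerofree} and \ref{mean}.

Adding the quantities in \eqref{steps} gives $D*k_{T_\Lambda}(y)\ll X^C\e^{-H}$. We apply Lemma \ref{unsmooth} to $\e^{-u}\psi(\e^u)$. As $X/T_\Lambda\ll X^C\e^{-H}$, we obtain $D(X)\ll X^C\e^{-H}$.

It remains to compare $H$ with $\omega^*(X)$. If $\lambda X/\ell\ge2\omega^*(X)$, then $\eta(\ell)X\ge\omega^*(X)$. Otherwise $1/\ell<2\omega^*(X)/(\lambda X)$, and
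\[
\omega(\ell)+\eta(\ell)X\ge\omega^*(X)-\frac{2XU(\ell)\log^2\ell}{\ell^2}\ge\omega^*(X)-C\,\frac{\omega^*(X)^2}{X}\,U(X)\log^2X.
\]
Therefore
\[
D(X)\ll X^C\exp\Bigl(-\omega^*(X)+C\,\frac{\omega^*(X)^2}{X}\,U(X)\log^2X\Bigr).
\]
If $\omega(u)=O(u^\beta)$ with $\beta<1$, choose $\tau<(1-\beta)/(1+\beta)$. By \eqref{size}, the last term in the exponent is then bounded, which proves Theorem \ref{main}(i). In general that term is $O(X^\tau\log^2X)$ with $\tau$ arbitrarily small, and for $\omega(u)=(1-\theta)u$ it is $O(\log^5X)$. This completes the proof of Theorem \ref{linear}.

\begin{thebibliography}{99}

\bibitem{BD} P. T. Bateman, H. G. Diamond, \emph{Asymptotic distribution of Beurling's generalized prime numbers}, in: Studies in Number Theory, Math. Assoc. Amer., 1969, 152--210.

\bibitem{Beurling} A. Beurling, \emph{Analyse de la loi asymptotique de la distribution des nombres premiers g\'en\'eralis\'es. I}, Acta Math. 68 (1937), 255--291.

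\bibitem{Broucke} F. Broucke, \emph{Note on a conjecture of Bateman and Diamond concerning the abstract PNT with Malliavin-type remainder}, arXiv:2012.06220.

\bibitem{Broucke25} F. Broucke, \emph{On the connection between zero-free regions and the error term in the Prime Number Theorem}, arXiv:2507.13780.

\bibitem{BDV} F. Broucke, G. Debruyne, J. Vindas, \emph{The optimal Malliavin-type remainder for Beurling generalized integers}, arXiv:2109.08509.

\bibitem{BR} F. Broucke, Sz. Gy. R\'ev\'esz, \emph{On Landau's ``local method'' for obtaining zero-free regions}, arXiv:2611.03356.

\bibitem{BV} F. Broucke, J. Vindas, \emph{A new generalized prime random approximation procedure and some of its applications}, arXiv:2102.08478.

\bibitem{DMV} H. G. Diamond, H. L. Montgomery, U. M. A. Vorhauer, \emph{Beurling primes with large oscillation}, Math. Ann. 334 (2006), 1--36.

\bibitem{DZ} H. G. Diamond, W.-B. Zhang, \emph{Beurling generalized numbers}, Amer. Math. Soc., Providence, RI, 2016.

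\bibitem{Gallagher} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970), 329--339.

\bibitem{GS} A. Granville, K. Soundararajan, \emph{The spectrum of multiplicative functions}, Ann. of Math. 153 (2001), 407--470.

\bibitem{Hall} R. S. Hall, \emph{The prime number theorem for generalized primes}, J. Number Theory 4 (1972), 313--320.

\bibitem{HB} D. R. Heath-Brown, \emph{Zero-free regions for Dirichlet $L$-functions, and the least prime in an arithmetic progression}, Proc. London Math. Soc. 64 (1992), 265--338.

\bibitem{Landau} E. Landau, \emph{Neuer Beweis des Primzahlsatzes und Beweis des Primidealsatzes}, Math. Ann. 56 (1903), 645--670.

\bibitem{Malliavin} P. Malliavin, \emph{Sur le reste de la loi asymptotique de r\'epartition des nombres premiers g\'en\'eralis\'es de Beurling}, Acta Math. 106 (1961), 281--298.

\bibitem{Nyman} B. Nyman, \emph{A general prime number theorem}, Acta Math. 81 (1949), 299--307.

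\bibitem{Pintz} J. Pintz, \emph{On the remainder term of the prime number formula II. On a theorem of Ingham}, Acta Arith. 37 (1980), 209--220.

\end{thebibliography}

\end{document}
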